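# Borel classes and deformation spaces of strictly convex projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\geqslant 31$, we construct a closed strictly convex real projective manifold with cyclic covers of every degree $s$ whose deformation spaces have at least $4^s$ connected components. These components stay distinct in all further finite covers, and their number cannot grow faster than exponentially. They are distinguished by a Borel class. More generally, let $\mathcal O\neq\mathbb Z$ be the ring of integers of a totally real field. For $d\geqslant 5i+6$, we construct a closed strictly convex $d$-manifold with holonomy in $\mathrm{SL}_{d+1}(\mathcal O)$ on which all the stable real cohomology of $\mathrm{SL}(\mathcal O)$ survives up to degree $i$. The manifolds are glued from arithmetic hyperbolic pieces, bent along walls that need not cross at right angles.

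## 1. Introduction

A closed real projective $d$-manifold $M$ is *properly convex* if it is the quotient of a properly convex domain $\Omega$ of the projective sphere $\mathbb S^d$ by a discrete group, which is then said to *divide* $\Omega$. It is *strictly convex* if moreover $\partial\Omega$ contains no segment. By Benoist [Ben04], this happens exactly when $\pi_1M$ is word-hyperbolic. The *deformation space* $\mathcal C(M)$ is the space of conjugacy classes of faithful representations $\pi_1M\to \mathrm{SL}^\pm_{d+1}(\mathbb R)$ whose image divides a properly convex domain.

### 1.1. Components of deformation spaces

For a closed surface of genus at least two, $\mathcal C(M)$ is a cell, by Goldman [Gol90]. Choi, Lee and Marquis [CLM22] determined the deformation spaces of irreducible, large, $2$-perfect Coxeter truncation polytopes of dimension $d\geqslant4$. Each is a union of cells, and there is more than one cell only in the presence of a subgroup $\mathbb Z^{d-1}$. Such polytopes exist only for $d\leqslant 9$. Their components are distinguished by cyclic products of Cartan matrices, which are read off from reflections and give no information about torsion-free covers.

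We show that in high dimension there can be many components, with neither torsion nor flats to account for them.

**Theorem A.** *For every $d\geqslant31$, there exist a closed strictly convex projective $d$-manifold $M_1$, cyclic covers $M_s\to M_1$ of every degree $s\geqslant1$, and a constant $C$ such that:*

- *the number of connected components of $\mathcal C(M_s)$ is at least $4^s$ and at most $C^s$;*
- *there are $4^s$ strictly convex structures on the smooth manifold $M_s$ whose pullbacks to any finite cover $M'$ lie in distinct components of $\mathcal C(M')$.*

### 1.2. Characteristic classes

A representation $\rho:\pi\to \mathrm{GL}_n(\mathbb R)$ has *Borel classes* $b_j(\rho)\in H^j(\pi;\mathbb R)$ for $j=5,9,13,\dots$. They are constant under deformation and change sign under duality. Hence they vanish for every deformation of a hyperbolic structure. They also vanish for every cover of a convex projective Coxeter polytope orbifold, since Coxeter groups are rationally acyclic. It is natural to ask whether strict convexity always forces them to vanish.

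Throughout the paper, $k\neq\mathbb Q$ is a totally real number field and $\mathcal O$ is its ring of integers. By Borel [Bor74], the real cohomology of $\mathrm{SL}(\mathcal O)=\bigcup_n \mathrm{SL}_n(\mathcal O)$ is the exterior algebra on the Borel classes of the real embeddings of $k$. Strict convexity imposes no relation among these classes.

**Theorem B.** *Let $i\geqslant1$ and $d\geqslant5i+6$. There exists a closed strictly convex projective $d$-manifold $M$ with holonomy in $\mathrm{SL}_{d+1}(\mathcal O)$ such that $H^j(\mathrm{SL}(\mathcal O);\mathbb R)\to H^j(M;\mathbb R)$ is injective for all $j\leqslant i$.*

For $i\geqslant5$, the holonomy of $M$ therefore cannot be deformed to its dual, into an orthogonal group, or to a representation factoring through a Coxeter group. This remains true in every finite cover.

**Remark 1.1.** The bounds on $d$ come from the method, and we do not claim that they are sharp. The class $b_5$ could already be nonzero in dimension $5$. We also do not decide whether $\mathcal C(M)$ can be disconnected for a closed *hyperbolic* manifold of large dimension.

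### 1.3. Hyperbolization of flat bundles

Both theorems rest on the following construction.

**Theorem C.** *Let $Y$ be a finite connected simplicial complex of dimension at most $i$, let $\eta:\pi_1Y\to \mathrm{SL}_r(\mathcal O)$ be any representation, and let $d\geqslant3i+r+3$. There exist a closed strictly convex projective $d$-manifold $M$ with holonomy $\rho$ in $\mathrm{SL}_{d+1}(\mathcal O)$, a compact connected polyhedron $T'$, and maps $u:T'\to Y$ and $\jmath:T'\to M$ such that:*

- *the map $u$ is surjective on rational homology;*
- *$\rho\circ\jmath_*=\tau\oplus(\eta\circ u_*)\oplus1$, where $\tau$ preserves a nondegenerate quadratic form over $k$.*

Bending along disjoint or orthogonal hypersurfaces is due to Johnson and Millson [JM87]. Kapovich [Kap07] bent along several hypersurfaces through one ridge, and Blayac and Viaggi [BV23] bent arithmetic pieces with corners. Monroe [Mon26] studies branched bending. Here the walls cross at non-right angles and in any number. This is possible because the arithmetic group is allowed to change each time a wall is crossed.

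We borrow three further ideas. The space $T'$ is a hyperbolization in the spirit of Charney and Davis [CD95], with wide pieces as in Ontaneda [Ont20]; see [BRR26] for an application of that procedure to primary characteristic classes. Congruence conditions control intersections and their signs, following Millson and Raghunathan [MR81]. The pieces are indexed by Sageev's consistent choices of half-spaces [Sag95]. Bloch invariants of convex projective $3$-manifolds were considered by Kim, Kim and Kuessner [KKK12].

### Organization of the paper

Section 2 collects criteria for convexity and the properties of Borel classes. Section 3 builds a closed manifold from an abstract system of walls. Section 4 hyperbolizes a union of cubes inside real hyperbolic space. Section 5 encodes a flat bundle by a system of walls and proves Theorems C and B. Section 6 proves Theorem A.

## 2. Preliminary

### 2.1. Quadratic forms

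Let $V=\mathbb R^{d+1}$. For a form $q$ of signature $(d,1)$, the set $\mathbb H(q)=\{q<0\}\subset\mathbb S^d$ consists of two copies of hyperbolic space. If $q(x)=-1$, the *norm at $x$* is the Euclidean form $q+2q(x,\cdot)^2$. We write $q^*$ for the dual form and set
$$\langle\ell,\ell'\rangle_q=|q^*(\ell,\ell')|\big/\sqrt{q^*(\ell)q^*(\ell')}$$
for spacelike covectors. Two distinct hyperplanes meet in $\mathbb H(q)$ if and only if this number is less than $1$. Otherwise, it is the hyperbolic cosine of their distance. We shall use the identities
$$\det(q+c\ell^2)=(1+c\,q^*(\ell))\det q,\qquad (q+c\ell^2)^*(\xi)=q^*(\xi)-\frac{c\,q^*(\xi,\ell)^2}{1+c\,q^*(\ell)}.\tag{1}$$

A form over $k$ is *admissible* if it has signature $(d,1)$ and its other Galois conjugates are positive definite. It is then anisotropic over $k$, and its integral orthogonal group acts cocompactly on $\mathbb H(q)$. A form or a covector is *integral* if its matrix has entries in $\mathcal O$. Integral forms with a given nonzero determinant fall into finitely many $\mathrm{GL}_{d+1}(\mathcal O)$-orbits [BHC62].

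We also need a standard coarse version of Helly's theorem.

**Lemma 2.1.** *There is a universal constant $\delta$ with the following property. If closed convex subsets of $\mathbb H^m$ intersect pairwise, and all but finitely many contain a point $o$, then some point is within $\delta$ of all of them.*

*Proof.* Let $F$ be a member farthest from $o$, and let $p$ be its point nearest to $o$. Let $F'$ be another member, with nearest point $p'$, and take $z\in F\cap F'$. The segment $[o,z]$ passes uniformly close to $p$ and to $p'$. Since $d(o,p')\leqslant d(o,p)$, the point $p$ is uniformly close to $[p',z]\subset F'$. ∎

### 2.2. Potentials

Let $M$ have an atlas in $\mathbb S^d$ with transition maps in $\mathrm{SL}^\pm(V)$. The cones over the charts form a bundle of rays over $M$. A *potential* is a negative $C^1$ function $Q$ on this bundle that is homogeneous of degree $2$. It is *piecewise quadratic* if each point has a neighborhood cut by finitely many hyperplanes into pieces, on each of which $Q$ is a form of signature $(d,1)$.

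Koszul's criterion [Kos68] (see also [CLT18]) says that a closed manifold is properly convex if it has a smooth potential whose Hessian has signature $(d,1)$. Equivalently, $\sqrt{-Q}$ has negative definite Hessian on affine charts.

**Lemma 2.2.** *A closed manifold with a piecewise quadratic potential $Q$ is properly convex, and $\sqrt{-Q}$ is concave on the cone over $\Omega$. One can replace $Q$ by a smooth potential with Hessian of signature $(d,1)$, without changing it near a given compact set along which it is locally quadratic.*

*Proof.* On an affine chart, $\psi=\sqrt{-Q}$ is $C^1$ and has negative definite Hessian on each piece. So its distributional Hessian is locally uniformly negative definite. Mollify $\psi$ in finitely many charts, leaving it unchanged near the given compact set, and patch the results $\psi_j$ with a partition of unity $\chi_j$. The Hessian of $\sum\chi_j\psi_j$ differs from $\sum\chi_j\operatorname{Hess}\psi_j$ by a term bounded by a constant times the $C^1$ norms of the $\psi_j-\psi$. These norms can be made arbitrarily small, so Koszul's criterion applies. Finally, a locally concave function on a convex cone is concave. ∎

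**Lemma 2.3.** *There is $\varepsilon_0=\varepsilon_0(d)>0$ with the following property. Let $M=\Omega/\Gamma$ be closed, with a piecewise quadratic potential. Suppose that whenever $x\in\Omega$ is interior to a piece with form $q$:*

- *the open ball of radius $2$ about $x$ in $\mathbb H(q)$ lies in $\Omega$;*
- *the form of every piece meeting this ball is $\varepsilon_0$-close to $q$, for the norm at $x$.*

*Then $\Omega$ is strictly convex.*

*Proof.* Use the Klein model of $\mathbb H(q)$ centered at $x$. Then $\Omega$ contains the Euclidean ball of radius $\tanh2>0.9$. If $y$ is in that ball and lies in a piece with form $q_y$, then $\Omega\subset\{q_y(y,\cdot)<0\}$ by concavity of $\sqrt{-Q}$. If all the $q_y$ were equal to $q$, these half-spaces would cut out the ball of radius $\coth2<1.04$. So, for small $\varepsilon_0$, the domain $\Omega$ lies in the ball of radius $1.1$. By continuity, every point of $\Omega$ is the origin of an affine chart in which $\Omega$ lies between the balls of radii $0.9$ and $1.1$.

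Suppose that the boundary of a planar section of $\Omega$ contains a maximal segment $[e_1,e_2]$, and let $e_3$ be a point of the section. As $t\to\infty$, the images of the section under $\operatorname{diag}(1,1,t)$ decrease to the triangle with vertices $e_1,e_2,e_3$. Apply the previous paragraph at the points $(1,1,1/t)$. The projective group acts properly on pointed properly convex domains [Bzc60], so we may pass to the limit. We obtain a triangle between two discs whose radii have ratio less than $2$, which is impossible. ∎

### 2.3. Borel classes

The class $b_j(\rho)$ is represented, up to a constant, by the form $\operatorname{tr}(g^{-1}dg)^j$, where $g$ is a Euclidean metric on the flat bundle of $\rho$. We use the following properties; see [BL95, §I].

- It is natural, additive under direct sums, and zero for representations of dimension one.
- It satisfies $b_j(\rho^*)=-b_j(\rho)$ for the dual representation $\rho^*$.
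- For a closed aspherical manifold $M$, it is constant on the components of $\operatorname{Hom}(\pi_1M,\mathrm{GL}_n(\mathbb R))$.

## 3. Bending along a wall system

### 3.1. Definitions

Let $H$ be a subgroup of $\mathrm{SL}_{d+1}(\mathcal O)$. A *wall system* consists of the following $H$-equivariant data:

- a set $\mathcal W$ of *walls*, each with an integral covector $\ell_w$ and a coefficient $c_w\in\mathcal O$;
- a set $X$ of functions $\sigma:\mathcal W\to\{0,1\}$, called *states*, each with an integral admissible form $q_\sigma$.

We denote by $\sigma^w$ the function obtained from $\sigma$ by changing its value at $w$, an operation called a *flip*. We set $F(\sigma)=\{w\mid\sigma^w\in X\}$ and impose three axioms.

- **(W1)** The group $H$ acts freely on $X$ with finitely many orbits. Each $F(\sigma)$ is finite, and its covectors are $q_\sigma$-spacelike and pairwise non-proportional.
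- **(W2)** If $w\in F(\sigma)$ and $\sigma(w)=0$, then $q_{\sigma^w}=q_\sigma+c_w\ell_w^2$.
- **(W3)** If the hyperplanes of $w,w'\in F(\sigma)$ meet in $\mathbb H(q_\sigma)$, then $w'\in F(\sigma^w)$.

Let $N\geqslant3$ be an integer. Let $\Gamma(N)$ be the principal congruence subgroup of $\mathrm{SL}_{d+1}(\mathcal O)$, and let $H(N)=H\cap\Gamma(N)$. A *pair* $(\sigma,q)$ consists of a state $\sigma$ and an integral admissible form $q$ with
$$q\equiv q_\sigma \pmod N,\qquad \det q=\det q_\sigma .$$
For a pair $(\sigma,q)$ and a wall $w$, put
$$\mathcal L(\sigma,q,w)=\{\ell\text{ integral}\mid \ell\equiv\ell_w \!\!\pmod N,\ \ q^*(\ell)=q_\sigma^*(\ell_w)\}.$$
The *hyperplanes of the pair* are the kernels in $\mathbb H(q)$ of the elements of $\mathcal L(\sigma,q,w)$, for $w\in F(\sigma)$.

The *flip* of the pair along such an $\ell$ is $(\sigma^w,q')$, where $q'=q\pm c_w\ell^2$, with the sign $+$ if and only if $\sigma(w)=0$. By (1), we have $\det q'=\det q_{\sigma^w}$. Every conjugate of $1\pm c_wq^*(\ell)=\det q_{\sigma^w}/\det q_\sigma$ is positive, so $q'$ is admissible. Thus the flip is again a pair. By (1) again, $\ell\in\mathcal L(\sigma^w,q',w)$, and flipping a second time along $\ell$ restores $(\sigma,q)$.

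### 3.2. Congruences determine the local geometry

A wall is *$s$-near* $\sigma$ if it belongs to $F(\sigma')$ for a state $\sigma'$ obtained from $\sigma$ by at most $s$ flips within $X$.

**Lemma 3.1.** *Fix $s$, and let $N$ be large. Let $w,w'$ be $s$-near $\sigma$. Suppose that $\ell\in\mathcal L(\sigma,q,w)$ and $\ell'\in\mathcal L(\sigma,q,w')$ define hyperplanes of $\mathbb H(q)$ at distance at most $10$. Then:*

1. *$q^*(\ell,\ell')=q_\sigma^*(\ell_w,\ell_{w'})$;*
2. *if $w=w'$, then $\ell=\ell'$;*
3. *if $w'\in F(\sigma)$ and $(\sigma^{w'},q')$ is the flip along $\ell'$, then $\ell\in\mathcal L(\sigma^{w'},q',w)$.*

*Proof.* The number $\det(q)\big(q^*(\ell,\ell')-q_\sigma^*(\ell_w,\ell_{w'})\big)$ lies in $N\mathcal O$. There are finitely many triples $(\sigma,w,w')$ modulo $H$. So this number is bounded independently of $N$, by the hypothesis on the distance, and so are its other conjugates, by the Cauchy–Schwarz inequality. It therefore vanishes for large $N$.

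If $w=w'$, we get $q^*(\ell-\ell')=0$, and $q^*$ is anisotropic. The last item follows from the first one and (1). ∎

**Lemma 3.2.** *Fix a state $\sigma$ and a compact set $Z_0\subset\mathbb H(q_\sigma)$. For large $N$, every hyperplane of $(\sigma,q_\sigma)$ that meets $Z_0$ is of the form $\ker\ell_w$ with $w\in F(\sigma)$.*

*Proof.* If $\ell\in\mathcal L(\sigma,q_\sigma,w)$ vanishes at a point of $Z_0$, then $\ell$ and all its conjugates are bounded. Since $\ell\equiv\ell_w\pmod N$, we get $\ell=\ell_w$. ∎

### 3.3. The gluing

Let $N$ be large. By Lemma 3.1, the hyperplanes of a pair form a locally finite family. Each comes from a unique wall $w$, by (W1) and anisotropy. A *chamber* of the pair is the closure in $\mathbb H(q)$ of a component of their complement.

Let $\ker\ell$ be a hyperplane of $(\sigma,q)$, and let $(\sigma^w,q')$ be the flip along it. The forms $q$ and $q'$ agree on $\ker\ell$. Suppose that another hyperplane of $(\sigma,q)$, coming from $w'$, meets $\ker\ell$. By Lemma 3.1(1), the hyperplanes of $w$ and $w'$ meet in $\mathbb H(q_\sigma)$. By (W3) and Lemma 3.1(3), that other hyperplane also belongs to $(\sigma^w,q')$. By symmetry, we obtain:

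> $(*)$ A pair and its flip along $\ell$ have the same hyperplanes meeting $\ker\ell$, coming from the same walls.

Take the disjoint union of all chambers of all pairs. By $(*)$, a facet in $\ker\ell$ of a chamber of $(\sigma,q)$ is also a facet of a unique chamber of $(\sigma^w,q')$ lying on the other side of $\ker\ell$. Glue these two chambers by the identity, and call the resulting space $\mathcal M$. The group $\Gamma(N)\times H(N)$ acts on $\mathcal M$. The first factor acts on forms, covectors and points, and the second on states and walls.

**Proposition 3.3.** *The quotient of $\mathcal M$ by $\Gamma(N)\times H(N)$ is a closed projective manifold with a piecewise quadratic potential. Its components are properly convex, and their holonomy is given by the projection to $\Gamma(N)$.*

*Proof.* Let $x$ lie in a chamber $E$ of $(\sigma,q)$, and let $\ell_1,\dots,\ell_t$ define the hyperplanes of the pair through $x$. By $(*)$, we may flip successively along any of them. The hyperplanes through $x$ do not change, and the resulting pair depends only on the set of hyperplanes flipped an odd number of times.

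These hyperplanes cut a neighborhood of $x$ into sectors. To each sector, assign the pair obtained by flipping along the hyperplanes that separate it from $E$. The corresponding chambers are precisely those glued to $E$ at $x$. Hence the tautological map $\mathcal M\to\mathbb S^d$ is a local homeomorphism. If we choose the signs so that $\ell_j\leqslant0$ on $E$, the forms of the chambers near $x$ combine into the function
$$Q=q+\sum_j\pm\,c_{w_j}\max(\ell_j,0)^2,$$
which is $C^1$.

There are finitely many pairs modulo $\Gamma(N)\times H(N)$, and the stabilizer of each acts properly and cocompactly on $\mathbb H(q)$. So the action on $\mathcal M$ is proper and cocompact. It is free because the group is torsion-free. Lemma 2.2 completes the proof. ∎

## 4. Hyperbolization of a union of cubes

Choose $\theta\in\mathcal O$ such that $q_0=-\theta x_0^2+x_1^2+\dots+x_m^2$ is admissible. Let $\mathbb H^m$ be the upper sheet of $\{q_0=-1\}$, and let $\Lambda$ be its stabilizer in $\mathrm O(q_0,\mathcal O)$.

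Given an integer $N_0\geqslant3$, a *grid hyperplane of color* $a\in\{1,\dots,m\}$ is the kernel of an integral covector $x\equiv x_a\pmod{N_0}$ with $q_0^*(x)=1$. It is co-oriented by $x$.

**Lemma 4.1.** *Given $R$, there are arbitrarily large $N_0$ such that:*

1. *two distinct grid hyperplanes at distance at most $R$ have different colors and are orthogonal;*
2. *at every point where $m$ grid hyperplanes meet, their co-orientations, ordered by color, define the same orientation of $\mathbb H^m$.*

*Proof.* The first item is proved as in Lemma 3.1.

For the second, the spinor norm takes finitely many values in $k^*/k^{*2}$ on the finitely generated group $\mathrm{SO}(q_0,\mathcal O)$. For each nontrivial value, choose a prime of $k$, not dividing $2\theta$, at which it is not a square. Let $N_1$ be divisible by these primes. The local congruence subgroups at these primes are pro-$p$ groups with $p$ odd, so they have trivial spinor norm. Hence every element congruent to $1$ modulo $N_1$ has trivial spinor norm over $k$, and in particular preserves $\mathbb H^m$. Take $N_0$ divisible by $\theta N_1$.

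Let $y_a\equiv x_a$, for $1\leqslant a\leqslant m$, define intersecting grid hyperplanes. These covectors are orthonormal. Define an integral vector $v$ by $\xi(v)=\det(\xi,y_1,\dots,y_m)$. Then $v\equiv e_0\pmod{N_0}$, and a Gram determinant gives $q_0(v)=-\theta$. So $y_0=-q_0(v,\cdot)/\theta$ is integral and congruent to $x_0$ modulo $N_1$. The matrix with rows $y_0,\dots,y_m$ lies in $\mathrm{SO}(q_0,\mathcal O)$ and is congruent to $1$ modulo $N_1$. It is thus an orientation-preserving isometry of $\mathbb H^m$ that takes our co-oriented hyperplanes to the coordinate ones. ∎

A *grid chamber* $G$ is the closure of a component of the complement of the grid hyperplanes. Let $n_a(G)\in\mathbb Z$ be the signed number of hyperplanes of color $a$ crossed on the way from a fixed grid chamber to $G$. Let $f_a$ be equal to $n_a+\frac12$ outside thin collars of these hyperplanes. Across each collar, let it interpolate monotonically and take an integer value exactly on the hyperplane. This value is the *level* of the hyperplane.

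The functions $f_a$ define a map from the closed oriented manifold $\mathbb H^m/\Lambda(N_0)$ to $\mathbb R^m/\mathbb Z^m$. By Lemma 4.1(2), its degree is nonzero. Pulling back the cover $\mathbb R^m$, we obtain a hyperbolic manifold $\hat M$ and a proper map $f:\hat M\to\mathbb R^m$ of nonzero degree. The preimage of a closed unit cube is a union of images of grid chambers.

**Lemma 4.2.** *There are constants $C_0\leqslant L_0$, depending only on $m$, with the following property. Let $L\geqslant L_0$ and $R=10^{m+2}L$. Let $K$ be a finite union of closed unit cubes, and let $T$ be a component of $f^{-1}(K)$. Then the developing map embeds the universal cover $\tilde T$ in $\mathbb H^m$, as a union of grid chambers, and:*

1. *the closed convex hull of $\tilde T$ lies within $C_0$ of $\tilde T$;*
2. *the intersection of $\tilde T$ with any grid hyperplane is connected;*
3. *a grid hyperplane within $L$ of $p\in\tilde T$ meets every grid chamber of $\tilde T$ containing $p$.*

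*Proof.* Let $p\in\tilde T$. At most $m$ grid hyperplanes pass within $10^{m+1}L$ of its image, and they are pairwise orthogonal. So there is a radius $\varrho\in\{L,10L,\dots,10^mL\}$ such that those within $10\varrho$ are already within $\varrho$. Their intersection contains a point $o$ within $2\varrho$ of the image of $p$.

In the ball of radius $4\varrho$ about $o$, the preimage of $T$ is a union $E$ of closed orthants. It is star-shaped about $o$, so it lifts to $\tilde T$, where it contains the ball of radius $L$ about $p$. Orthogonal projection to one of the hyperplanes preserves each orthant, which gives (3).

Let $y,y'\in E$ lie in orthants separated by a set $J$ of hyperplanes. Apply Lemma 2.1 to the segment $[y,y']$ and the members of $J$. Some point of the segment is within $2\delta$ of all these hyperplanes, hence within a distance depending only on $m$ of their intersection. Its projection to that intersection lies in both orthants. So the path distance in $E$ exceeds the hyperbolic distance by at most a constant $C_1=C_1(m)$.

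Geodesics of $\tilde T$ therefore develop to $L$-local $(1,C_1)$-quasi-geodesics. If $L_0$ is large, they are global quasi-geodesics with constants depending only on $m$. Two points with the same image are then close enough to lie in one set $E$, so they coincide.

By stability of quasi-geodesics, $\tilde T$ is uniformly quasi-convex, which gives (1). A geodesic of $\tilde T$ joining two points of a grid hyperplane stays within $L_0$ of that hyperplane. Its projection to the hyperplane lies in $\tilde T$, as in (3). This proves (2). ∎

## 5. The wall system of a flat bundle

Let $Y,\eta,i,r,d$ be as in Theorem C, and set $m=3i+2$. We shall choose four constants in the following order, each large compared with the previous ones:
$$L,\qquad N_0,\qquad \kappa,\qquad N.$$
The integer $N_0$ is given by Lemma 4.1 with $R=10^{m+2}L$, and $\kappa$ is an integer. Implied constants in $O(\cdot)$ are independent of $\kappa$ and $N$.

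### 5.1. A slowly varying metric

After barycentric subdivision, color the vertices of $Y$ by $1,\dots,i+1$ so that adjacent vertices have different colors. Let $\varphi_a$ be the sum of the barycentric coordinates of the vertices of color $a$. Since $Y$ embeds in $\mathbb R^{2i+1}$, it has a piecewise linear embedding in $\mathbb R^m$ whose first $i+1$ coordinates are
$$t_a=\varphi_a-\tfrac1{3(i+1)}.$$
Choose a neighborhood $U$ of $Y$ and a retraction $\pi:U\to Y$ that changes these coordinates by less than $\frac1{6(i+1)}$. For $y\in U$, we then have:

- if $t_a(y)\geqslant0$, then $\varphi_a(\pi y)>0$;
- $t_a(y)\geqslant\frac1{2(i+1)}$ for some $a\leqslant i+1$.

Put $n=\kappa^4$, and let $K\subset nU$ be the union of the unit cubes meeting $nY$. Let $U'$ be the component of the interior of $K$ containing $nY$. Some component of $f^{-1}(U')$ maps to $U'$ with nonzero degree, hence surjectively on rational homology. Let $T$ be the component of $f^{-1}(K)$ containing it. Then the map
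$$u=\pi\circ(f/n):T\to Y$$
is surjective on rational homology.

Write $V=V_0\oplus V_1\oplus V_2$, with summands of dimensions $m+1$, $r$ and $d-m-r\geqslant1$. The group $H=\pi_1T$ acts on $V$ by $\tau\oplus(\eta\circ u_*)\oplus1$, where $\tau:H\to\Lambda(N_0)$ is the holonomy of $T$. By Lemma 4.2, $\tau$ is injective, so we regard $H$ as a torsion-free subgroup of $\mathrm{SL}_{d+1}(\mathcal O)$. We regard $\tilde T$ as a subset of $V_0\subset V$.

To each vertex $v$ of $\tilde Y$, assign equivariantly a basis $\lambda_{v,1},\dots,\lambda_{v,r}$ of the integral covectors on $V_1$. Put $g_v=\sum_b\lambda_{v,b}^2$. For adjacent vertices, these forms are comparable up to a uniform factor, at every real embedding of $k$.

Let $a\leqslant i+1$. If $p\in\tilde T$ and $f_a(p)\geqslant0$, then $\tilde u(p)$ lies in the open star of a unique vertex $v_a(p)$ of color $a$, and $v_a$ is locally constant. For a grid chamber $G\subset\tilde T$, define
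$$g_G=\sum_{a\leqslant i+1,\ n_a(G)\geqslant1}n_a(G)\,g_{v_a(G)},\qquad q_G=q_0\oplus g_G\oplus q_2,$$
where $q_2$ is the sum of the squares of the coordinates on $V_2$.

Call a grid hyperplane $A$ *active* if it meets $\tilde T$, has color $a\leqslant i+1$, and has level at least $1$ there. By Lemma 4.2(2), the function $v_a$ is constant on $A\cap\tilde T$. We write $\lambda_{A,b}$ and $g_A$ for the covectors and the form attached to its value. The definitions give two properties.

- **(G1)** If two grid chambers $G,G'\subset\tilde T$ share a point, then $g_{G'}-g_G=\sum\pm g_A$. The sum is over the active hyperplanes separating them, with the sign $+$ when $G'$ is on the positive side.
- **(G2)** Each $q_G$ is admissible. If an active hyperplane $A$ meets $G$, then $g_A\leqslant O(\kappa^{-4})\,g_G$ at every real embedding.

Indeed, for (G2), some $n_a(G)$ with $a\leqslant i+1$ is at least $\frac n{2(i+1)}-1$, and the vertices $v_a(p)$ attached to one point $p$ lie in a common simplex.

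### 5.2. Walls and states

Put $\delta'=2\delta+C_0$. Fix a family $\mathcal A$ of $k$-rational hyperplanes of $\mathbb H^m$, made of finitely many $\Lambda$-orbits, and a constant $D_1$ such that:

- $\mathcal A$ contains the kernel of every integral covector $x$ with $q_0^*(x)=1$;
- any two points at distance at least $D_1$ are separated by two members of $\mathcal A$ that are farther than $\delta'$ from both points.

Such a family exists because rational hyperplanes are dense and $\Lambda$ is cocompact. It is locally finite. By anisotropy, no two of its members are asymptotic, so disjoint members are a definite distance apart.

Let $s_0$ be $2r+1$ times the largest number of members of $\mathcal A$ that meet a ball of radius $\delta+2$. Put $D=D_1+\delta'$, and choose
$$L\geqslant\max\big(L_0,(s_0+2)D\big).$$
None of these choices depends on $N_0$ or $\kappa$. For large $N_0$, we can choose integral defining covectors $x_A$, for $A\in\mathcal A$, equivariantly under $\Lambda(N_0)$. For a grid hyperplane we use its given covector.

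Let $Z$ be the closed convex hull of $\tilde T$. Each $A\in\mathcal A$ that meets $Z$ is the *base* of one or several walls.

- If $A$ is not active, it carries one wall, with covector $x_A$ and coefficient $0$.
- If $A$ is active, it carries $2r+1$ walls. One has covector $x_A$ and coefficient $-r/\kappa^2$. The others have covectors $x_A\pm\kappa\lambda_{A,b}$ and coefficient $1/(2\kappa^2)$.

The point of this choice is that each coefficient is small, while for every active $A$
$$\sum_{w\text{ with base }A}c_w\ell_w^2=g_A.\tag{2}$$

A function $\sigma:\mathcal W\to\{0,1\}$ *selects*, for each wall $w$ with base $A$, the closed half-space $\{x_A\geqslant0\}$ of $\mathbb H^m$ if $\sigma(w)=1$, and $\{x_A\leqslant0\}$ otherwise. We call $\sigma$ a *state* if the selected half-spaces intersect pairwise and all but finitely many of them contain a given point. The last condition does not depend on the point. A *center* of $\sigma$ is a point of $\tilde T$ within $\delta'$ of every selected half-space.

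**Lemma 5.1.** *Every state has a center. Centers of two states that are equal or differ by one flip are within $D_1$ of each other. The base of every wall in $F(\sigma)$ is within $D$ of every center of $\sigma$.*

*Proof.* Apply Lemma 2.1 to $Z$ and the selected half-spaces, and then apply Lemma 4.2(1). This gives a center.

If two centers are at distance at least $D_1$, then two members of $\mathcal A$ separate them and are farther than $\delta'$ from both. These hyperplanes meet $Z$, and the two states differ on their walls. This proves the second assertion.

For $w\in F(\sigma)$, centers of $\sigma$ and $\sigma^w$ are within $\delta'$ of opposite sides of the base of $w$. The last assertion follows. ∎

Only finitely many states have a center in a given compact set, and $H$ acts cocompactly on $\tilde T$. So $H$ acts on the set $X$ of states with finitely many orbits. Its stabilizers are finite, hence trivial.

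### 5.3. Forms

Let $G\subset\tilde T$ be a grid chamber. For a wall $w$ with active base $A$, let $\sigma_G(w)$ be $1$ or $0$ according as $G$ is on the positive or negative side of $A$. For $\sigma\in X$, define
$$q_\sigma=q_G+\sum_{w\text{ with active base}}\big(\sigma(w)-\sigma_G(w)\big)\,c_w\ell_w^2 .$$
The sum is finite. By (G1) and (2), the result does not depend on $G$, so it is $H$-equivariant.

**Lemma 5.2.** *For large $\kappa$, every $q_\sigma$ is admissible. If $w,w'$ have bases $A,A'$ within $L$ of a center of $\sigma$, then*
$$q_\sigma^*(\ell_w)=q_0^*(x_A)+O(\kappa^{-2}),\qquad \langle\ell_w,\ell_{w'}\rangle_{q_\sigma}=\langle x_A,x_{A'}\rangle_{q_0}+O(\kappa^{-2}).$$

*Proof.* Choose $G$ containing the center $p$. Measure sizes with the norm of $q_G$ at $p$, and with the conjugates of $q_G$ at the other embeddings.

At most $i+1$ active hyperplanes pass within $L$ of $p$, and they all meet $G$ by Lemma 4.2(3). For these, $x_A=O(1)$, and $\kappa\lambda_{A,b}=O(\kappa^{-1})$ by (G2). The functions $\sigma$ and $\sigma_G$ differ only on walls whose bases are within $\delta'$ of $p$. Since $c_w=O(\kappa^{-2})$, we get $q_\sigma=q_G+O(\kappa^{-2})$ at every embedding. The estimates follow, because $V_0$ and $V_1$ are $q_G$-orthogonal. ∎

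**Proposition 5.3.** *For large $\kappa$, multiplying all the forms $q_\sigma$ and all the coefficients $c_w$ by $2\kappa^2$ gives a wall system.*

*Proof.* The rescaled data are integral. Axiom (W2) holds by definition, and (W1) follows from Lemmas 5.1 and 5.2.

For (W3), suppose that the hyperplanes of $w,w'\in F(\sigma)$ meet. Disjoint members of $\mathcal A$ are a definite distance apart, so the bases of $w$ and $w'$ meet, by Lemma 5.2. Any two closed half-spaces bounded by these bases then intersect. Since $\sigma^w$ and $\sigma^{w'}$ are states, flipping both walls also gives a state. ∎

We now have the space $\mathcal M$ of Section 3. The rescaling changes neither the hyperbolic metrics nor the relative sizes of forms, and we omit it from the estimates.

### 5.4. Strict convexity

**Proposition 5.4.** *For large $\kappa$ and $N$, every component of the quotient of $\mathcal M$ satisfies the hypotheses of Lemma 2.3.*

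*Proof.* Let $x$ be interior to a chamber of $(\sigma,q)$. Let $\gamma$ be a segment from $x$ in $\mathbb H(q)$, of length at most $2$, that avoids all $k$-rational subspaces of codimension $2$. Follow $\gamma$ in $\mathcal M$. It crosses hyperplanes $\ker\ell_1,\ker\ell_2,\dots$, coming from walls $w_1,w_2,\dots$, and it enters chambers of pairs $(\sigma_1,q_1'),(\sigma_2,q_2'),\dots$. We claim that for $j\leqslant s_0+1$,
$$\ell_j\in\mathcal L(\sigma,q,w_j)\qquad\text{and}\qquad q_j'=q+O(\kappa^{-2})\ \text{ for the norm at }x.$$

Assume this for smaller indices. Then, for $t<j$, the segment $\gamma$ lies in $\mathbb H(q_t')$ and has length at most $3$ there. It meets both $\ker\ell_j$ and $\ker\ell_t$. We apply Lemma 3.1(3), with $s=s_0+1$, to the flips along $\ell_{j-1},\dots,\ell_1$ in turn. This gives $\ell_j\in\mathcal L(\sigma,q,w_j)$.

By Lemma 5.1, the base of $w_j$ is within $jD\leqslant L$ of a center of $\sigma$. If $c_{w_j}\neq0$, then $q^*(\ell_j)=1+O(\kappa^{-2})$ by Lemma 5.2. Since $\ker\ell_j$ meets $\gamma$, the covector $\ell_j$ is bounded for the norm at $x$. So $c_{w_j}\ell_j^2=O(\kappa^{-2})$, which proves the claim.

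Suppose that there are $s_0+1$ crossings. The hyperplanes $\ker\ell_j$ are distinct, and pairwise within distance $2$ in $\mathbb H(q)$. By Lemma 3.1(2), the walls $w_j$ are distinct. By Lemmas 3.1(1) and 5.2, their bases are pairwise within distance $3$. By Lemma 2.1, these bases all meet one ball of radius $\delta+2$. This contradicts the definition of $s_0$.

Hence all of $\gamma$ lifts to $\mathcal M$, and the forms along it are $O(\kappa^{-2})$-close to $q$. Such segments fill a dense subset of the ball of radius $2$. The proposition follows, since $\Omega$ is convex by Proposition 3.3. ∎

### 5.5. Proofs of Theorems C and B

*Proof of Theorem C.* Let $p\in\tilde T$. The hyperplane $\ker\ell_w$ contains $p$ exactly when the base of $w$ does. These hyperplanes cut a neighborhood of $p$ in $\mathbb S^d$ into sectors.

For a sector $S$, let $\sigma_S(w)=1$ if $\ell_w>0$ at the points of $S$ near $p$, and let $\sigma_S(w)=0$ otherwise. All the selected half-spaces contain $p$. So $\sigma_S$ is a state with center $p$, and every wall through $p$ belongs to $F(\sigma_S)$. Moreover $q_{\sigma_S}(p)=q_G(p)<0$, where $G$ is a grid chamber containing $p$.

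By Lemma 3.2 and cocompactness, if $N$ is large, then for every $p$ the pair $(\sigma_S,q_{\sigma_S})$ has no other hyperplane through $p$. Thus $S$ determines a chamber of this pair. Adjacent sectors give chambers that are glued together. They all define one point $\tilde\jmath(p)\in\mathcal M$.

If $p'\in\tilde T$ is near $p$, it lies in the closure of some sector $S$, and $\tilde\jmath(p')$ is the point $p'$ of the corresponding chamber. So $\tilde\jmath$ is continuous. It is equivariant for the diagonal map $H(N)\to\Gamma(N)\times H(N)$.

Let $T'=\tilde T/H(N)$, and let $M$ be the component of the quotient of $\mathcal M$ that contains its image. The induced map $\jmath:T'\to M$ has holonomy $\tau\oplus(\eta\circ u_*)\oplus1$. The map $T'\to Y$ is surjective on rational homology, since $T'\to T$ is a finite cover. Finally, $M$ is strictly convex by Proposition 5.4 and Lemma 2.3. ∎

*Proof of Theorem B.* By homological stability [vdK80], the map
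$$H_j(\mathrm{GL}_{2i+2}(\mathcal O);\mathbb Q)\to H_j(\mathrm{GL}(\mathcal O);\mathbb Q)$$
is surjective for $j\leqslant i$, and its target is finite-dimensional. Choose a finite connected complex $Y$ of dimension at most $i$, and a representation $\eta_0:\pi_1Y\to\mathrm{GL}_{2i+2}(\mathcal O)$, whose homology maps onto these targets.

Let $\eta=\eta_0\oplus(\det\eta_0)^{-1}$. It has dimension $r=2i+3$, and it has the same Borel classes as $\eta_0$ at every real embedding. By Borel's theorem, $\eta$ induces an injection $H^j(\mathrm{SL}(\mathcal O);\mathbb R)\to H^j(Y;\mathbb R)$ for $j\leqslant i$.

Apply Theorem C, noting that $3i+r+3=5i+6$. Every conjugate of $\tau$ is self-dual, so its Borel classes vanish. Hence $\rho\circ\jmath_*$ and $\eta\circ u_*$ induce the same map on the exterior algebra $H^*(\mathrm{SL}(\mathcal O);\mathbb R)$. Since $u^*$ is injective, the theorem follows. ∎

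## 6. Components of deformation space

Take $i=5$ and $d\geqslant31$, and let $M$ be the manifold constructed in the proof of Theorem B. There is a class $z\in H_5(T';\mathbb Q)$ with
$$\beta=\langle b_5(\rho),\jmath_*z\rangle\neq0 .$$
We shall cut out of $M$ a block that contains this class and is hyperbolic near its boundary. The structure on such a block can be replaced by its dual without changing it near the boundary.

### 6.1. Mirrors

Choose $p_*\in\tilde T$ on no base. It determines a state $\sigma_*$, whose form $q_*$ is a multiple of $q_G$ for the grid chamber $G$ containing $p_*$. For a unit vector $e\in V_2$, consider the geodesic
$$t\mapsto\cosh(t)\,p_*+\sinh(t)\,e$$
of $\mathbb H(q_*)$. Each $\ell_w$ vanishes on $V_2$ and not at $p_*$. So neither this geodesic nor its endpoints meet any $\ker\ell_w$.

Choose integral covectors $\mu_1,\mu_2$ whose hyperplanes cut off small neighborhoods of the two endpoints. We may assume that these hyperplanes are farther than $10$ from each other, from $\mathbb H^m$, and from the hyperplanes of the walls in $F(\sigma_*)$. These choices are made before the choice of $N$.

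For each pair $(\sigma,q)$ with $\sigma\in H(N)\sigma_*$, a *mirror of type* $a\in\{1,2\}$ is the kernel in $\mathbb H(q)$ of an integral covector $\mu$ with
$$\mu\equiv\mu_a\pmod N,\qquad q^*(\mu)=q_*^*(\mu_a).$$
For large $N$, the proof of Lemma 3.1 shows that the mirrors are farther than $10$ from each other and from the hyperplanes of the pair. They therefore define two disjoint, closed, co-oriented hypersurfaces $\Sigma_1,\Sigma_2$ of $M$.

Apply the proof of Lemma 3.2 to two compact sets. The first is the set of centers of $\sigma_*$; this shows that $\jmath(T')$ misses $\Sigma_1\cup\Sigma_2$. The second is the segment of our geodesic between $\ker\mu_1$ and $\ker\mu_2$; this shows that its interior meets no hyperplane of the pair and no mirror.

Cut $M$ along $\Sigma_1\cup\Sigma_2$, and let $B$ be the component containing $\jmath(T')$. Then $\partial B=\partial_1B\sqcup\partial_2B$, where $\partial_aB$ comes from $\Sigma_a$ and is nonempty.

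### 6.2. Proof of Theorem A

Take copies $B_1,\dots,B_{2s}$ of $B$, indexed modulo $2s$. Glue $B_t$ to $B_{t+1}$ by the identity, along $\partial_1B$ for odd $t$ and along $\partial_2B$ for even $t$. The result is a closed connected manifold $M_s$, which is a cyclic cover of $M_1$ of degree $s$.

Near a mirror the potential is a single form $q$. The $q$-orthogonal reflections in the mirrors therefore define a projective structure on $M_s$, with a piecewise quadratic potential.

The hypotheses of Lemma 2.3 still hold. Indeed, a segment as in Proposition 5.4 cannot meet both a mirror and a hyperplane of a pair, because they are too far apart. So a ball of radius $2$ either avoids the mirrors, and is as in $M$, or meets one, and lies in a region where the potential is a single form. Thus $M_s$ is strictly convex, and $\pi_1M_s$ is word-hyperbolic.

By Lemma 2.2, choose a smooth potential $Q$ on $M_s$, with Hessian of signature $(d,1)$, that is unchanged near the mirrors. The Legendre map $x\mapsto\frac12\,dQ_x$ is a homogeneous local diffeomorphism to $V^*$. Composing the charts of $B_t$ with it gives a new projective structure on $B_t$, with the dual holonomy. In the new charts, the same function $Q$ has the inverse Hessian, up to a positive factor, so its signature is again $(d,1)$.

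Near $\partial B_t$, the Legendre map is linear, with determinant $\pm\det q_*$. We may thus identify $V^*$ with $V$ so that the new charts differ there from the old ones by elements of $\mathrm{SL}^\pm(V)$.

Given $\epsilon\in\{\pm1\}^{2s}$, make this replacement on the blocks $B_t$ with $\epsilon_t=-1$. We obtain a projective structure on the smooth manifold $M_s$, with potential $Q$. It is properly convex by Koszul's criterion, and strictly convex because $\pi_1M_s$ is word-hyperbolic. Let $\rho_\epsilon$ be its holonomy, and let $z_t$ be the copy of $\jmath_*z$ in $B_t$. Then
$$\langle b_5(\rho_\epsilon),z_t\rangle=\epsilon_t\,\beta\qquad(1\leqslant t\leqslant2s).$$
So the $4^s$ classes $b_5(\rho_\epsilon)$ are distinct. They remain distinct in any finite cover, because pullback is injective on real cohomology. Since $b_5$ is constant on components, this proves the lower bound and the second item.

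For the upper bound, the representations that define $\mathcal C(M_s)$ form a union of components of $\operatorname{Hom}(\pi_1M_s,\mathrm{SL}^\pm_{d+1}(\mathbb R))$, by Koszul [Kos68] and Benoist [Ben05]. Lifting a triangulation of $M_1$, we get a presentation of $\pi_1M_s$ with $O(s)$ generators and with relations of length at most $3$. The representation variety is then defined by equations of bounded degree in $O(s)$ variables. By Milnor [Mil64], it has at most $C^s$ components. ∎
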